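\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\numberwithin{equation}{section}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\vep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}

\begin{document}
\title[Generic extinction for fast diffusion]{Generic extinction for fast diffusion in domains: below, at and beyond the Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Below the Sobolev exponent, nonnegative solutions of the Cauchy--Dirichlet problem for the fast diffusion equation vanish with a separable asymptotic profile. At and beyond this exponent, profiles still exist in many domains, such as annuli. We prove that they are \emph{never stable}, and that in \emph{every} smooth bounded domain a generic solution violates the separable extinction rate. The Sobolev exponent is thus the exact threshold for the picture of Berryman and Holland, whatever the shape of the domain. At the threshold, a generic solution forms \emph{exactly one bubble} if the stationary problem has at most countably many solutions. Below it, a generic solution selects a weakly stable profile and, if that profile is nondegenerate, attains the optimal rate of Akagi and Maekawa. The proofs combine a universal eigenvalue bound with a cone inequality which requires no compactness of the orbit.
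\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$, $N\ge3$, be a bounded domain with smooth boundary and let $q>2$. We consider nonnegative solutions of
\begin{equation}\label{FD}
\partial_t(u^{q-1})=\Delta u \ \text{ in }\Omega\times(0,\infty),\qquad u|_{\partial\Omega}=0,\qquad u(\cdot,0)=u_0 .
\end{equation}
No upper bound is imposed on $q$, and $2^*:=2N/(N-2)$. The data are taken from
$$
\D:=\{u_0\in C^1(\overline\Omega)\colon u_0>0\text{ in }\Omega,\ \ u_0=0\text{ and }\partial_\nu u_0<0\text{ on }\partial\Omega\}.
$$
Every nontrivial bounded nonnegative solution enters this set instantly. With the $C^1$ norm, $\D$ is an open subset of a Banach space. A property is called \emph{generic} if it holds on a countable intersection of open dense subsets of $\D$.

We start with the \emph{qualitative} theory. The solution vanishes at a finite time $t_*=t_*(u_0)$. The function
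$$
v(x,s):=(t_*-t)^{-1/(q-2)}u(x,t),\qquad s:=\log\frac{t_*}{t_*-t},
$$
which we call the \emph{orbit} of $u_0$, solves
\begin{equation}\label{RE}
\partial_s(v^{q-1})=\Delta v+\lambda v^{q-1},\qquad v|_{\partial\Omega}=0,\qquad \lambda:=\frac{q-1}{q-2}.
\end{equation}
A \emph{profile} is a positive classical solution of
\begin{equation}\label{EF}
-\Delta\phi=\lambda\phi^{q-1}\ \text{ in }\Omega,\qquad \phi=0\ \text{ on }\partial\Omega .
\end{equation}

\begin{theorem}[\cite{BH,DKV,FS}]\label{T:known}
If an orbit is bounded in $L^\infty(\Omega)$, then it converges uniformly to a profile as $s\to\infty$. If $q<2^*$, every orbit is bounded.
\end{theorem}

The first assertion is the convergence theorem of Feireisl and Simondon \cite{FS} for bounded nonnegative solutions, which does not restrict the exponent. The limit is nonzero because $t_*(v(s))=1$.

The \emph{quantitative} theory is governed by the eigenvalues $\mu_1(w)<\mu_2(w)\le\cdots$ of
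\begin{equation}\label{EV}
-\Delta e=\mu\,w^{q-2}e,\qquad e\in H^1_0(\Omega).
\end{equation}
For a profile, $\mu_1(\phi)=\lambda$, and $\nu_j(\phi):=\mu_j(\phi)-\lambda(q-1)$ are the eigenvalues of the linearized operator. For $q<2^*$, sharp exponential convergence to nondegenerate profiles is due to Bonforte and Figalli \cite{BF21}. Akagi and Maekawa \cite{AM} extended it to sign-changing solutions in arbitrary bounded domains. When $\nu_2(\phi)>0$, their estimate for an orbit converging to $\phi$ reads
\begin{equation}\label{AMrate}
\|v(s)-\phi\|_{H^1_0(\Omega)}^2\le C\e^{-\lambda_0s},\qquad\lambda_0:=\frac{2\nu_2(\phi)}{q-1}.
\end{equation}
They also proved that it is optimal for suitable data near a least-energy profile. Degenerate profiles are treated in \cite{CMS,CS,AIM}, and stability in \cite{AK13,AK14}.

Much less is known for $q\ge2^*$; see the survey \cite{BF24}. In star-shaped domains there is no profile, by Pohozaev's identity, so all orbits are unbounded. In other domains profiles do exist: in annuli for every $q$, in domains with nontrivial homology for $q=2^*$ \cite{BC}, and in domains with a small hole for $q$ slightly above $2^*$ \cite{DFM}. In an annulus they attract all radial data. For $q=2^*$, Jin and Xiong \cite{JXb} showed that an orbit either converges or bubbles. Bubbling solutions are described in \cite{GK}, and solutions with several bubbles are constructed in \cite{SWZ}. These results leave open which behavior is typical, and whether a suitable domain can make separable extinction stable beyond the Sobolev exponent.

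The first purpose of this paper is to show that no domain can. The second is to identify the typical behavior at the Sobolev exponent. We begin with the stationary problem.

\begin{theorem}[Universal eigenvalue bound]\label{T:spec}
For every $q>2$, every profile satisfies
$$
\mu_2(\phi)<\frac{N+2}{N-2}\,\mu_1(\phi),\qquad\text{that is,}\qquad\nu_2(\phi)<\lambda\,(2^*-q).
$$
In particular, if $q\ge2^*$, every profile has Morse index at least two.
\end{theorem}

Least-energy profiles satisfy $\mu_2\ge(q-1)\mu_1$. Letting $q\nearrow2^*$, we see that no smaller constant works for all $q$.

\begin{theorem}[Generic selection of profiles]\label{T:gen}
Let $q>2$. For generic $u_0\in\D$ the following holds. If the orbit is bounded, then its limit $\phi$ satisfies $\nu_2(\phi)\ge0$. If moreover $\nu_2(\phi)>0$, then
\begin{equation}\label{exact}
\limsup_{s\to\infty}\frac1s\log\|v(s)-\phi\|_{H^1_0(\Omega)}^2=-\lambda_0 .
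\end{equation}
\end{theorem}

\begin{corollary}[The Sobolev exponent is the threshold in every domain]\label{C:thr}
\
\begin{enumerate}
\item[(i)] If $q<2^*$, a generic orbit converges to a profile with $0\le\lambda_0<2(2^*-q)/(q-2)$.
\item[(ii)] If $q\ge2^*$, every profile is unstable: there are data arbitrarily $C^1$-close to it whose orbits leave a fixed $L^\infty$-neighborhood of it. Moreover, for generic $u_0\in\D$,
$$
\limsup_{t\nearrow t_*}\,(t_*-t)^{-1/(q-2)}\|u(t)\|_{L^r(\Omega)}=\infty\quad\text{ for all }\ \tfrac N2(q-2)<r\le\infty .
$$
\end{enumerate}
\end{corollary}

For $q=2^*$, let $U$ be a positive radial solution of $-\Delta U=\lambda U^{q-1}$ in $\R^N$. The \emph{bubbles} are the functions $U_{b,r}:=r^{-(N-2)/2}U((\cdot-b)/r)$.

\begin{theorem}[Generic one-bubble extinction]\label{T:bub}
Let $q=2^*$. For generic $u_0\in\D$, one of the following holds.
\begin{enumerate}
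\item[(i)] There are $b(s)\in\Omega$ and $r(s)>0$ such that, as $s\to\infty$,
$$
\|\nabla(v(s)-U_{b(s),r(s)})\|_{L^2(\R^N)}\to0,\qquad\frac{r(s)}{\operatorname{dist}(b(s),\partial\Omega)}\to0 .
$$
\item[(ii)] The $\omega$-limit set of $v$ in $L^2(\Omega)$ is an uncountable continuum of nonnegative solutions of \eqref{EF}.
\end{enumerate}
Hence {\rm(i)} is generic whenever there are at most countably many profiles. If $\Omega$ is star-shaped, {\rm(i)} holds on an open dense subset of $\D$.
\end{theorem}

There are at most countably many profiles if all of them are nondegenerate, which is a generic property of the domain \cite{ST}.

Two things are not achieved here. For $q>2^*$ we show that the separable rate fails generically, but we do not determine the rate which replaces it. For $q=2^*$ we do not exclude alternative (ii) in domains with a continuum of profiles.

The test functions in Theorem \ref{T:spec} are those of Hersch \cite{He}, as developed in \cite{LY,EI}. For $q=2^*$ the theorem is a close relative of their bounds for conformal metrics. Replacing the volume comparison by a Hardy-type inequality makes the bound independent of $q$. In the dynamical part we use the weighted operators and the potential variable of \cite{AM}, and a cone condition of the kind introduced in \cite{MS}. Near a single profile, invariant manifolds were constructed in \cite{CS}. The idea that generic data avoid unstable singularity models is familiar from mean curvature flow \cite{CM}. The additional difficulty here is that bubbling orbits have no limit to linearize at.

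Section \ref{S:pre} collects known facts and Section \ref{S:spec} proves Theorem \ref{T:spec}. Section \ref{S:sep} shows how nearby orbits separate. This is applied to bounded orbits in Section \ref{S:gen} and to bubbling orbits in Section \ref{S:bub}.

\bigskip\noindent
{\bf Notation.} We put $p:=q-1$, so that $\lambda=p/(p-1)$, and $\rho:=v^p$. The norm and inner product of $H^1_0(\Omega)$ are $\|\cdot\|$ and $(\cdot,\cdot)$, and $\|\cdot\|_r$ is the $L^r$ norm. We write $H:=H^{-1}(\Omega)$ and $G:=(-\Delta)^{-1}$, an isometry of $H$ onto $H^1_0(\Omega)$. Functions in $H^1_0(\Omega)$ are extended by zero. For $a\in L^{N/2}(\Omega)$, the operator $A_ae:=G(ae)$ is compact and self-adjoint in $H^1_0(\Omega)$, and
\begin{equation}\label{Sob}
\|A_a\|\le C_N\|a\|_{N/2}.
\end{equation}
For $a=pw^{p-1}$ its eigenvalues are $p/\mu_j(w)$.

\section{Preliminaries}\label{S:pre}

We refer to \cite{BF24} for well-posedness, comparison and the estimates \eqref{BCr} and \eqref{smooth} below. If $u$ solves \eqref{FD} and $\kappa>0$, then
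\begin{equation}\label{scal}
u^\kappa(t):=\kappa^{1/p}u(\kappa^{-1/\lambda}t)
\end{equation}
is the solution with $u^\kappa(0)^p=\kappa u_0^p$. It has the same orbit as $u$. By comparison, if $|\tilde u_0^p-u_0^p|\le\vep u_0^p$ with $\vep<1$, then
\begin{equation}\label{comp}
u^{1-\vep}\le\tilde u\le u^{1+\vep},\qquad|t_*(\tilde u_0)/t_*(u_0)-1|\le\vep ,
\end{equation}
where the superscripts are meant as in \eqref{scal}.

By the regularity theorem of Jin and Xiong \cite{JXr}, valid for all $q>2$, the functions $u$ and $\partial_tu$ are bounded in $C^1(\overline\Omega)$, and $u$ is comparable to $\operatorname{dist}(\cdot,\partial\Omega)$, locally uniformly in $t\in(0,t_*)$. Hence $|\partial_tu|\le Cu$ on compact subintervals of $(0,t_*)$. Together with \eqref{comp}, this shows that $(u_0,s)\mapsto v(s)$ is continuous from $\D\times(0,\infty)$ to $C(\overline\Omega)$.

The B\'enilan--Crandall inequality $(p-1)t\,\partial_tu\le u$ gives
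\begin{equation}\label{BCr}
v(s')^{p-1}\le\e^2v(s)^{p-1}\quad\text{ for }\ 1\le s\le s'\le s+1 .
\end{equation}
The $L^r$--$L^\infty$ smoothing effect, applied to the data $v(s)$, gives for $r>\frac N2(q-2)$ with $r\ge p$
\begin{equation}\label{smooth}
\sup_{s\ge1}\|v(s)\|_r<\infty\ \Longrightarrow\ \sup_{s\ge0}\|v(s)\|_\infty<\infty .
\end{equation}

As in \cite{AK13,AM}, we use the functionals
$$
J(w):=\frac12\|w\|^2-\frac\lambda q\|w\|_q^q,\qquad K(w):=\frac pq\|w\|_q^q-\frac\lambda2\|w^p\|_H^2 .
$$
They satisfy $J-\lambda K=\frac12\|J'\|_H^2$. Along an orbit, $\partial_s\rho=-J'(v)$ and
\begin{equation}\label{diss}
\frac{\d}{\d s}K(v)=-\|\partial_s\rho\|_H^2,\qquad\frac{\d}{\d s}J(v)\le-\frac{4p}{q^2}\|\partial_sv^{q/2}\|_2^2 .
\end{equation}
The quotient $Q(u):=\|u\|^2/\|u\|_q^2$ is nonincreasing in time, and $\frac{\d}{\d t}\|u\|_q^{q-2}=-Q(u)/\lambda$. Hence every orbit is bounded in $H^1_0(\Omega)\cap L^q(\Omega)$. If $q\le2^*$, it is also bounded away from zero in $L^q(\Omega)$.

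For two orbits $v$ and $\tilde v$ we set
$$
y:=\tilde v-v,\qquad\zeta:=G(\tilde\rho-\rho),\qquad\tilde a:=p\int_0^1(v+\sigma y)^{p-1}\,\d\sigma .
$$
Then $\tilde a\ge v^{p-1}$ and
\begin{equation}\label{diff}
\partial_s\zeta=\lambda\zeta-y,\qquad\zeta=A_{\tilde a}y .
\end{equation}
Since $(y,\zeta)\ge0$, the function $\e^{-\lambda s}\|\zeta(s)\|$ is nonincreasing. Comparing an orbit with its time translates, we get
\begin{equation}\label{res}
\|\partial_s\rho(s)\|_H^2\le\e^{2\lambda}\int_{s-1}^s\|\partial_s\rho\|_H^2\,\d\sigma\quad\text{ for }\ s>1 .
\end{equation}
If $q\le2^*$ or the orbit is bounded, then $K(v)$ is bounded below, so $\|\partial_s\rho(s)\|_H\to0$. In that case
$$
J_\infty(u_0):=\lim_{s\to\infty}J(v(s))=\lambda\inf_{s>0}K(v(s)).
$$
For $q\le2^*$, the function $J_\infty$ is thus a decreasing limit of continuous functions on $\D$, and hence upper semicontinuous.

We call $u_0\in\D\cap C^2(\Omega)$ \emph{regular} if $|\Delta u_0|\le Mu_0^p$ for some $M$.

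\begin{lemma}\label{L:reg}
Regular data are dense in $\D$. If $u_0$ is regular and $t_1<t_*$, then $|\partial_tu|\le Cu$ in $\Omega\times(0,t_1)$.
\end{lemma}

\begin{proof}
Smooth elements are dense in $\D$. For smooth $u_0$, take $\chi_j\in C_c^\infty(\Omega)$ with $0\le\chi_j\nearrow1$. Then $G(-\chi_j\Delta u_0)\to u_0$ in $W^{2,r}(\Omega)$ for all finite $r$, hence in $C^1(\overline\Omega)$. These functions are regular for large $j$.

If $u_0$ is regular, $(1\pm Mt)^{1/(p-1)}u_0$ are a supersolution and a subsolution. Thus $(1-Mh)^\lambda u_0^p\le u(h)^p\le(1+Mh)^\lambda u_0^p$ for small $h>0$. By comparison, $u(t+h)$ lies between the functions \eqref{scal} with $\kappa=(1\pm Mh)^\lambda$. Differentiating at $h=0$, we get
$$
(1-Mt)\,\partial_tu\ge-\frac{M}{p-1}u,\qquad(1+Mt)\,\partial_tu\le\frac M{p-1}u .
$$
This is the claim for small $t$. For later times it was recalled above.
\end{proof}

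\section{Proof of Theorem \ref{T:spec}}\label{S:spec}

Since $\phi^q$ is bounded and has compact support, the function
$$
(b,r)\longmapsto\int_\Omega\log\Big(r+\frac{|x-b|^2}r\Big)\phi^q\,\d x
$$
tends to $+\infty$ as $(b,r)$ leaves the compact subsets of $\R^N\times(0,\infty)$. Let $(b,r)$ be a minimum point and put
$$
X:=\frac{\big(2r(x-b),\ r^2-|x-b|^2\big)}{r^2+|x-b|^2}\in\R^{N+1},\qquad W:=\frac{r^2}{(r^2+|x-b|^2)^2}.
$$
The first-order conditions say that $\int_\Omega X\phi^q\,\d x=0$. So each $\phi X_i$ is orthogonal to the first eigenfunction $\phi$ of \eqref{EV}. We have $|X|=1$ and $\sum_i|\nabla X_i|^2=4NW$. Summing the Rayleigh inequalities for the $\phi X_i$, we obtain
\begin{equation}\label{Her}
\mu_2(\phi)\int_\Omega\phi^q\,\d x\le\sum_{i=1}^{N+1}\|\phi X_i\|^2=\|\phi\|^2+4N\int_\Omega W\phi^2\,\d x .
\end{equation}
The function $\psi:=(r^2+|x-b|^2)^{-(N-2)/2}$ solves $-\Delta\psi=N(N-2)W\psi$, and it is positive on $\overline\Omega$. Therefore
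$$
\|\phi\|^2-N(N-2)\int_\Omega W\phi^2\,\d x=\int_\Omega\psi^2|\nabla(\phi/\psi)|^2\,\d x>0 .
$$
The right-hand side of \eqref{Her} is thus less than $(1+\frac4{N-2})\|\phi\|^2$. Since $\|\phi\|^2=\lambda\int_\Omega\phi^q\,\d x$, the theorem follows. \qed

\section{Separation of nearby orbits}\label{S:sep}

One unstable direction of \eqref{RE} merely changes the extinction time. In this section we show that a second one can be excited from the initial time, and that it then keeps growing.

\subsection{Linearization on a finite time interval}

\begin{lemma}\label{L:lin}
Let $u_0$ be regular with $t_*(u_0)=1$ and let $s_0>0$. There is a bounded linear operator $L\colon H\to H$ with dense range and the following property. If $\tilde v$ solves \eqref{RE} with $\tilde\rho(0)=u_0^p+g$ and $|g|\le\vep u_0^p$, then
\begin{equation}\label{lin}
\|\tilde\rho(s_0)-\rho(s_0)-Lg\|_H\le o(1)\|g\|_H\quad\text{ as }\ \vep\to0 .
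\end{equation}
Moreover,
\begin{equation}\label{Lsc}
Lu_0^p=\e^{s_0}\rho(s_0)-\lambda^{-1}(\e^{s_0}-1)\,\partial_s\rho(s_0).
\end{equation}
\end{lemma}

\begin{proof}
We work in the time $t\in[0,t_0]$, where $t_0:=1-\e^{-s_0}$, and put $a:=pu^{p-1}$. By Lemma \ref{L:reg}, $|\partial_ta|\le Ca$. Hence the symmetric forms $\mathsf a(t;w,w'):=\int_\Omega ww'/a\,\d x$ are coercive and Lipschitz in $t$ on the fixed space $L^2(\Omega;u_0^{1-p}\d x)$. This space is densely embedded in $H$, and the associated operators in $H$ are $\mathsf A(t)w=-\Delta(w/a)$. By Lions' theorem, the problem
$$
\partial_tw+\mathsf A(t)w=0,\qquad w(0)=g\in H
$$
has a unique solution, and $\int_0^{t_0}\mathsf a(t;w,w)\,\d t\le\frac12\|g\|_H^2$. We define $Lg:=\e^{\lambda s_0}w(t_0)$.

The difference $\tilde w:=\tilde u^p-u^p$ solves the same problem with $a$ replaced by $\hat a:=\tilde w/(\tilde u-u)$, understood as $a$ where $\tilde u=u$. By \eqref{comp} and Lemma \ref{L:reg}, $\hat a/a\to1$ uniformly as $\vep\to0$. Young's inequality gives
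$$
\frac12\frac{\d}{\d t}\|\tilde w-w\|_H^2=-\int_\Omega(\tilde w-w)\Big(\frac{\tilde w}{\hat a}-\frac wa\Big)\d x\le\frac14\int_\Omega\frac{(a-\hat a)^2}{a\hat a}\,\frac{w^2}a\,\d x ,
$$
and \eqref{lin} follows. Applying \eqref{lin} to the family \eqref{scal} and differentiating at $\kappa=1$, we get \eqref{Lsc}.

Let $f$ be orthogonal to the range of $L$, and let $\chi$ solve $\partial_t\chi+\mathsf A(t_0-t)\chi=0$ with $\chi(0)=f$. Then $(w(t),\chi(t_0-t))_H$ is constant for every $g$, so $\chi(t_0)=0$. We conclude by backward uniqueness \cite{LM}, whose proof is short. As long as $\chi\ne0$ and $t>0$, the quotient $\mathcal N:=\mathsf a(\chi,\chi)/\|\chi\|_H^2$ satisfies
$$
\mathcal N'\le C\mathcal N-2\,\frac{\|\mathsf A\chi\|_H^2\|\chi\|_H^2-(\mathsf A\chi,\chi)_H^2}{\|\chi\|_H^4}\le C\mathcal N .
$$
Since $(\log\|\chi\|_H^2)'=-2\mathcal N$, a nonzero $\chi$ cannot reach zero. Hence $f=0$.
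\end{proof}

\subsection{A cone inequality}

For an orthogonal projection $P$ in $H^1_0(\Omega)$, we write $P^\perp:=I-P$ and $\V_P(z):=\|Pz\|^2-\|P^\perp z\|^2$.

\begin{lemma}\label{L:cone}
Let $0<\alpha<\beta$, $\gamma:=(\alpha+\beta)/2$ and $M\ge1$. There are $\delta_0,c_0>0$, depending only on these numbers, $N$ and $q$, with the following property. Let $0<a_0\in L^{N/2}(\Omega)$ be such that $A_{a_0}$ has no eigenvalue in $(1/\beta,1/\alpha)$, and let $P$ be its spectral projection for $[1/\alpha,\infty)$. Suppose that, for $s\in[0,1]$,
$$
\partial_s\zeta=\lambda\zeta-y,\qquad\zeta=A_{a(s)}y,\qquad a_0\le Ma(s),\qquad\|a(s)-a_0\|_{N/2}\le\delta_0 ,
$$
where $\zeta,y\in L^2(0,1;H^1_0(\Omega))$. Then
$$
\V_P(\zeta(1))\ge\e^{2(\lambda-\gamma)}\V_P(\zeta(0))+c_0\|\zeta(1)\|^2 .
$$
\end{lemma}

\begin{proof}
Put $B:=A_{a_0}^{-1}P$, so that $0\le B\le\alpha$, and set
$$
F:=(B\zeta,\zeta)\le\alpha\|P\zeta\|^2,\qquad E:=(y,\zeta)=\int_\Omega ay^2\,\d x .
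$$
We have
$$
(P\zeta,y)=\int_\Omega a_0(B\zeta)y\,\d x=F+\int_\Omega(a_0-a)(B\zeta)y\,\d x .
$$
Since $|a-a_0|\le Ma$, the Cauchy--Schwarz inequality and \eqref{Sob} bound the last integral by $C\sqrt{\delta_0E}\,\|\zeta\|$. Therefore
\begin{equation}\label{dV}
\frac12\frac{\d}{\d s}\V_P(\zeta)=(2P\zeta-\zeta,\lambda\zeta-y)\ge\lambda\V_P(\zeta)+(1-\sqrt{\delta_0})E-2F-C\sqrt{\delta_0}\|\zeta\|^2 .
\end{equation}
Next, let $\psi:=B\zeta+\beta P^\perp\zeta$. Then
$$
(\psi,\zeta)=F+\beta\|P^\perp\zeta\|^2,\qquad\int_\Omega a_0\psi^2\,\d x\le F+\beta\|P^\perp\zeta\|^2 .
$$
Expanding $\int_\Omega a(y-\psi)^2\,\d x\ge0$, we obtain
$$
E\ge2(\psi,\zeta)-\int_\Omega a\psi^2\,\d x\ge F+\beta\|P^\perp\zeta\|^2-C\delta_0\|\zeta\|^2 .
$$
We insert this into \eqref{dV}. For small $\delta_0$ we get
\begin{align*}
\frac12\frac{\d}{\d s}\V_P(\zeta)&\ge\lambda\V_P(\zeta)-\alpha\|P\zeta\|^2+\beta\|P^\perp\zeta\|^2-C\sqrt{\delta_0}\|\zeta\|^2\\
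&\ge(\lambda-\gamma)\V_P(\zeta)+\frac{\beta-\alpha}4\|\zeta\|^2 .
\end{align*}
It remains to integrate and to use $\|\zeta(s)\|\ge\e^{-\lambda}\|\zeta(1)\|$, which follows from $E\ge0$.
\end{proof}

\subsection{Separation along a slowly moving orbit}

\begin{proposition}\label{P:sep}
Let $\lambda/p<\alpha<\beta$ and $\gamma:=(\alpha+\beta)/2$. There are $\delta,c>0$, depending only on $\alpha,\beta,N,q$, with the following property. Let $v$ be the orbit of a regular datum $u_0$, and assume that
\begin{enumerate}
\item[(a)] $\|\partial_s\rho(s)\|_H\to0$ and $\liminf_{s\to\infty}\|v(s)\|>0$;
\item[(b)] $\sup_{0\le\sigma\le1}\|v(s+\sigma)^{p-1}-v(s)^{p-1}\|_{N/2}\to0$ as $s\to\infty$;
\item[(c)] for some $k\ge2$ and all large $s$, $\mu_k(v(s))\le p\alpha$ and $\mu_{k+1}(v(s))\ge p\beta$.
\end{enumerate}
Let $P_n$ be the projection onto the first $k$ eigenfunctions of \eqref{EV} for $w=v(n+1)$. For a second orbit $\tilde v$, put $V_n:=\V_{P_n}(\zeta(n))$. Then the following hold for every sufficiently large integer $n_0$.
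\begin{enumerate}
\item[(i)] $\|P_{n+1}-P_n\|\le c/4$ for $n\ge n_0$.
\item[(ii)] If $n\ge n_0$ and
\begin{equation}\label{close}
\|\tilde a(s)-pv(s)^{p-1}\|_{N/2}\le\delta\quad\text{ for }\ n\le s\le n+1,
\end{equation}
then
\begin{equation}\label{grow}
V_{n+1}\ge\e^{2(\lambda-\gamma)}V_n+c\|\zeta(n+1)\|^2 .
\end{equation}
\item[(iii)] Every neighborhood of $u_0$ in $\D$ contains a datum for which $V_{n_0}>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\delta_0,c_0$ from Lemma \ref{L:cone} with $M=p\e^2$, and put $\delta:=\delta_0/2$ and $c:=c_0/2$. Let $a_n:=pv(n+1)^{p-1}$. By (c), the spectrum of $A_{a_n}$ avoids $(1/\beta,1/\alpha)$ for large $n$. Hence $\|P_{n+1}-P_n\|\le C\|A_{a_{n+1}}-A_{a_n}\|$, which tends to zero by (b) and \eqref{Sob}. This proves (i).

On $[n,n+1]$ we have $a_n\le p\e^2v^{p-1}\le M\tilde a$ by \eqref{BCr}. By (b) and \eqref{close}, we also have $\|\tilde a-a_n\|_{N/2}\le\delta_0$. Lemma \ref{L:cone} applied to \eqref{diff} gives
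$$
\V_{P_n}(\zeta(n+1))\ge\e^{2(\lambda-\gamma)}V_n+2c\|\zeta(n+1)\|^2 .
$$
By (i), replacing $P_n$ with $P_{n+1}$ on the left costs at most $\frac c2\|\zeta(n+1)\|^2$. This proves (ii).

For (iii) we may assume $t_*(u_0)=1$, by \eqref{scal}. Let $L$ be given by Lemma \ref{L:lin} with $s_0=n_0$. Below, $o(1)$ refers to $n_0\to\infty$. Since $\lambda G\rho=v+G\partial_s\rho$, assumptions (a) and (b) and formula \eqref{Lsc} yield
$$
\frac{\|A_{a_{n_0}}v(n_0)-\frac p\lambda v(n_0)\|}{\|v(n_0)\|}=o(1),\qquad\frac{\|\lambda\e^{-n_0}GLu_0^p-v(n_0)\|}{\|v(n_0)\|}=o(1).
$$
As $p/\lambda>1/\beta$, the unit vector $e_1:=GLu_0^p/\|GLu_0^p\|$ satisfies $\|P_{n_0}^\perp e_1\|\le1/10$ for large $n_0$. Fix such an $n_0$.

Since $k\ge2$, the range of $P_{n_0}$ contains a unit vector $f\perp e_1$. Since $L$ has dense range, there is $h\in C_c^\infty(\Omega)$ such that $e_2:=GLh$ satisfies $\|e_2-f\|\le1/10$. For $z=x_1e_1+x_2e_2$ we then have $\|z\|\ge0.9|x|$ and $\|P_{n_0}^\perp z\|\le0.15|x|$. Thus
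\begin{equation}\label{plane}
\V_{P_{n_0}}(z)=\|z\|^2-2\|P_{n_0}^\perp z\|^2\ge\tfrac12|x|^2 .
\end{equation}
The data $\tilde u_0:=(u_0^p+\vep h)^{1/p}$ converge to $u_0$ in $\D$ as $\vep\to0$. Their orbits start from $\tilde\rho(0)=(1+\theta)(u_0^p+\vep h)$, where $\theta:=t_*(\tilde u_0)^{-\lambda}-1=O(\vep)$ by \eqref{comp}. By \eqref{lin},
$$
\zeta(n_0)=\theta\,GLu_0^p+\vep e_2+o(\vep)\quad\text{ as }\ \vep\to0 .
$$
By \eqref{plane}, $V_{n_0}>0$ for small $\vep>0$.
\end{proof}

\section{Proofs of Theorem \ref{T:gen} and Corollary \ref{C:thr}}\label{S:gen}

A bounded orbit converges uniformly to a profile, so it satisfies (a) and (b) of Proposition \ref{P:sep}. For a profile $\phi$, let $k\ge2$ be the largest index with $\mu_k(\phi)=\mu_2(\phi)$.

\begin{proof}[Proof of Theorem {\rm\ref{T:gen}}]
Let $\nu_2(\phi)<0$. We choose $\alpha,\beta$ with
$$
\mu_k(\phi)<p\alpha<p\beta<\min\{\mu_{k+1}(\phi),p\lambda\},
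$$
so that $\lambda/p<\alpha$ and $\gamma<\lambda$. There is $r_\phi>0$ such that the inequalities in (c), and \eqref{close}, hold whenever the two orbits lie in the closed $L^\infty$-ball of radius $r_\phi$ about $\phi$. For $m\ge1$, the set
$$
F_{\phi,m}:=\{u_0\in\D\colon\|v(s)-\phi\|_\infty\le r_\phi\text{ for all }s\ge m\}
$$
is closed. Suppose that it has interior points. Then one of them is regular, by Lemma \ref{L:reg}. Proposition \ref{P:sep} provides a second point of $F_{\phi,m}$ such that $V_{n_0}>0$ and \eqref{grow} holds for all $n\ge n_0$. Hence $V_n\to\infty$. This is impossible, because $V_n\le\|\zeta(n)\|^2$ is bounded. So $F_{\phi,m}$ is nowhere dense.

Since $C(\overline\Omega)$ is separable, countably many of the open balls of radius $r_\phi$ about $\phi$ cover all profiles with $\nu_2<0$. The data whose orbits converge to such a profile therefore lie in countably many sets $F_{\phi,m}$. This proves the first assertion.

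Now let $\nu_2(\phi)>0$. Then $q<2^*$ by Theorem \ref{T:spec}. Such profiles are nondegenerate, hence isolated, hence at most countable in number. For rational $\kappa>\nu_2(\phi)/p$ and $m\ge1$, consider the closed set
$$
F:=\{u_0\in\D\colon\|v(s)-\phi\|_q\le m\e^{-\kappa s}\text{ for all }s\ge1\}.
$$
We choose $\mu_k(\phi)<p\alpha<p\beta<\mu_{k+1}(\phi)$ with $\beta<\lambda+\kappa$. Since $q/(q-2)>N/2$, (c) and \eqref{close} hold at all large times, uniformly for orbits starting in $F$. If $F$ had interior points, we would find as above two points of $F$ with
$$
0<\e^{2(\lambda-\gamma)(n-n_0)}V_{n_0}\le V_n\le\|\zeta(n)\|^2\le C\e^{-2\kappa n}\quad\text{ for all }\ n\ge n_0 .
$$
This contradicts $\gamma<\lambda+\kappa$. Outside these countably many nowhere dense sets, the limit superior in \eqref{exact} is at least $-\lambda_0$. The opposite inequality is \eqref{AMrate}, that is, \cite[Theorem 1.2]{AM}.
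\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{C:thr}}]
Part (i) follows from Theorems \ref{T:known}--\ref{T:gen}. If $q\ge2^*$, every profile has $\nu_2<0$ by Theorem \ref{T:spec}. It is unstable because $F_{\phi,1}$ is nowhere dense. By Theorem \ref{T:gen}, a generic orbit is unbounded in $L^\infty(\Omega)$. By \eqref{smooth}, it is unbounded in $L^r(\Omega)$ for every $r>\frac N2(q-2)$.
\end{proof}

\section{One-bubble extinction at the Sobolev exponent}\label{S:bub}

In this section $q=2^*$, so that $q/(q-2)=N/2$. Let $E_*$ be the energy $J$ of a bubble, computed over $\R^N$. Every profile has energy larger than $E_*$, since the best Sobolev constant is not attained in $\Omega$.

\subsection{A spectral gap near bubbling configurations}

We recall Struwe's compactness theorem \cite{St,BC}. Let $w_n\ge0$ be bounded in $H^1_0(\Omega)$ with $J'(w_n)\to0$ in $H$. Then, along a subsequence,
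\begin{equation}\label{Str}
\Big\|\nabla\Big(w_n-\phi-\sum_{i=1}^jU_{b_n^i,r_n^i}\Big)\Big\|_{L^2(\R^N)}\to0,\qquad J(w_n)\to J(\phi)+jE_* .
\end{equation}
Here $\phi$ is a profile or zero, $j\ge0$, $r_n^i/\operatorname{dist}(b_n^i,\partial\Omega)\to0$, and for $i\ne l$
\begin{equation}\label{orth}
\frac{r_n^i}{r_n^l}+\frac{r_n^l}{r_n^i}+\frac{|b_n^i-b_n^l|^2}{r_n^ir_n^l}\to\infty .
\end{equation}
The \emph{components} are the bubbles, together with $\phi$ if $\phi\ne0$. Let $\ell$ be their number. The first two eigenvalues of \eqref{EV} on $\R^N$ with $w=U$ are $\lambda$ and $p\lambda$, as one sees by stereographic projection. We put $\mu_*(0):=p\lambda$, and $\mu_*(\phi):=\min\{p\lambda,\mu_2(\phi)\}$ for a profile. In both cases $\mu_*(\phi)>\lambda$.

\begin{lemma}\label{L:gap}
If $w_n>0$ satisfies \eqref{Str}, then $\liminf\mu_{\ell+1}(w_n)\ge\mu_*(\phi)$. If $\ell\ge1$, then $\limsup\mu_\ell(w_n)\le\lambda$.
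\end{lemma}

\begin{proof}
By \eqref{orth} and $r_n^i\to0$, the product of any two distinct components tends to zero in $L^{q/2}$. Hence
\begin{equation}\label{wts}
\Big\|w_n^{q-2}-\phi^{q-2}-\sum_iU_{b_n^i,r_n^i}^{q-2}\Big\|_{L^{N/2}(\R^N)}\to0 .
\end{equation}
Let $Y_n$ be the span of the orthogonal projections of the components onto $H^1_0(\Omega)$. Each projection differs from its component by $o(1)$ in the Dirichlet norm. The projections are asymptotically orthogonal for both quadratic forms in \eqref{EV}, and the Rayleigh quotient of each tends to $\lambda$. This gives the upper bound.

Let $e_n\perp Y_n$ with $\|e_n\|=1$. Along a subsequence, $e_n\rightharpoonup e^0$, and $(r_n^i)^{(N-2)/2}e_n(b_n^i+r_n^i\,\cdot)\rightharpoonup e^i$ in $\dot H^1(\R^N)$. Then $e^0\perp\phi$ and $e^i\perp U$ for $i\ge1$. By \eqref{orth} and Bessel's inequality, $\sum_{i\ge0}\|\nabla e^i\|_2^2\le1$. By \eqref{wts},
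$$
\int_\Omega w_n^{q-2}e_n^2\,\d x\to\int_\Omega\phi^{q-2}(e^0)^2\,\d x+\sum_{i\ge1}\int_{\R^N}U^{q-2}(e^i)^2\,\d x\le\frac1{\mu_*(\phi)} .
$$
The lower bound follows from the min-max principle.
\end{proof}

Let $\phi$ be a profile or zero. We fix $\alpha,\beta$ with $\lambda<p\alpha<p\beta<\mu_*(\phi)$, so that $\gamma<\lambda$. Arguing by contradiction with \eqref{Str} and Lemma \ref{L:gap}, we find for each $B>0$ numbers $r,\eta_0>0$ such that every positive $w\in H^1_0(\Omega)$ satisfies
\begin{equation}\label{gap}
\begin{gathered}
\|w\|\le B,\quad\|w-\phi\|_2\le r,\quad\|J'(w)\|_H\le\eta_0\\
\Longrightarrow\quad\mu_i(w)\notin[p\alpha,p\beta]\ \text{ for all }i .
\end{gathered}
\end{equation}

\begin{lemma}\label{L:bdd}
An orbit which is precompact in $L^q(\Omega)$ is bounded in $L^\infty(\Omega)$.
\end{lemma}

\begin{proof}
Testing \eqref{RE} with $v^2$, we get
$$
\frac p{p+2}\frac{\d}{\d s}\int_\Omega v^{p+2}\,\d x+\frac89\|v^{3/2}\|^2=\lambda\int_\Omega v^{p+2}\,\d x .
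$$
For any $M>0$, the inequalities of H\"older and Sobolev give
$$
\int_\Omega v^{p+2}\,\d x\le C\|v^{p-1}1_{\{v>M\}}\|_{N/2}\|v^{3/2}\|^2+M^{p+2}|\Omega| .
$$
By precompactness, the coefficient of $\|v^{3/2}\|^2$ is uniformly small for large $M$. Hence $\frac{\d}{\d s}\int v^{p+2}\le-c\int v^{p+2}+C$. Since $p+2>q=\frac N2(q-2)$, \eqref{smooth} applies.
\end{proof}

\subsection{Proof of Theorem \ref{T:bub}}

Along any orbit, every sequence $s_n\to\infty$ has a subsequence for which $v(s_n)$ satisfies \eqref{Str} with $\ell\ge1$. So $J_\infty\ge E_*$, and equality implies alternative (i). The $\omega$-limit set in $L^2(\Omega)$ is compact and connected, and it consists of nonnegative solutions of \eqref{EF}. If (ii) fails, it is a single point. It therefore suffices to show that the data for which $v(s)$ converges in $L^2(\Omega)$ and $J_\infty>E_*$ form a meager set.

For each integer $B$, we cover the nonnegative solutions of \eqref{EF} by countably many open $L^2$-balls with centers $\phi$ and radii $r$ as in \eqref{gap}. The data in question then lie in countably many sets of the form
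$$
F:=\Big\{u_0\in\D\colon J_\infty(u_0)\ge E_*+\frac1m,\ \ \|v(s)\|\le B\text{ and }\|v(s)-\phi\|_2\le r\text{ for }s\ge m\Big\}.
$$
These sets are closed. Suppose that one of them contains a nonempty open set.

\smallskip\noindent
\emph{Step 1: an open set of slow orbits.} Let $\delta,c$ be given by Proposition \ref{P:sep}. For two orbits starting in $F$ and $s\ge m$,
$$
\|y\|_q^q\le\int_\Omega(\tilde\rho-\rho)\,y\,\d x\le2B\|\zeta\| .
$$
Hence there is $\delta_1>0$, independent of the orbits, such that \eqref{close} holds whenever $n\ge m$ and $\|\zeta(s)\|\le\delta_1$ on $[n,n+1]$. Let $\eta>0$ be small in terms of $c$, $\delta_1$ and $\eta_0$.

As a pointwise limit of continuous functions, $J_\infty$ has a continuity point in the interior of $F$. So there are a ball $O\subset F$ around this point and $s_1\ge m$ such that $K(v(s_1))-J_\infty/\lambda\le\eta^2$ on $O$. By \eqref{diss} and \eqref{res}, all orbits starting in $O$ satisfy
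\begin{equation}\label{slow}
\|J'(v(s))\|_H\le\e^\lambda\eta\le\eta_0,\qquad\|\rho(s+\sigma)-\rho(s)\|_H\le\eta
\end{equation}
for $s\ge s_1+1$ and $0\le\sigma\le1$. By \eqref{gap} and continuity, the number $k$ of eigenvalues $\mu_i(v(s))<p\alpha$ is constant on $O\times[s_1+1,\infty)$. By Lemma \ref{L:gap}, every limit configuration of these orbits has $1\le\ell\le k$ components.

\smallskip\noindent
\emph{Step 2: the case $k=1$.} Every limit configuration has one component. It is not a bubble, because $J_\infty>E_*$. So each orbit starting in $O$ is precompact in $H^1_0(\Omega)$, and bounded by Lemma \ref{L:bdd}. This contradicts Corollary \ref{C:thr} (ii).

\smallskip\noindent
\emph{Step 3: the case $k\ge2$.} Take a regular $u_0\in O$. Its orbit satisfies (a) and (c) of Proposition \ref{P:sep}. By \eqref{diss}, $\sup_{0\le\sigma\le1}\|v(s+\sigma)^{q/2}-v(s)^{q/2}\|_2\to0$, which gives (b). For a large $n_0\ge s_1+1$, we thus find a second datum in $O$ with $V_{n_0}>0$ and $\|\zeta(n_0)\|\le\delta_1/2$.

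We claim that $V_n>0$ and $\|\zeta(n)\|\le\delta_1/2$ for all $n\ge n_0$. Assume this for some $n$. By \eqref{slow}, $\|\zeta(s)-\zeta(n)\|\le2\eta$ on $[n,n+1]$, so \eqref{close} and \eqref{grow} hold. Put $x:=\|\zeta(n+1)\|$. Since $\gamma<\lambda$ and $V_n>0$, \eqref{grow} gives $V_{n+1}>0$ and
\begin{align*}
cx^2\le V_{n+1}-V_n&\le2\|P_{n+1}-P_n\|\,x^2+\|\zeta(n+1)-\zeta(n)\|\,\|\zeta(n+1)+\zeta(n)\|\\
&\le\frac c2x^2+2\eta(2x+2\eta).
\end{align*}
Hence $x\le C\eta$, with $C$ depending only on $c$, and $x\le\delta_1/2$ by the choice of $\eta$. This proves the claim.

Consequently \eqref{grow} holds for all $n\ge n_0$, and $V_n\to\infty$. This contradicts $V_n\le\|\zeta(n)\|^2\le\delta_1^2$. So every $F$ is nowhere dense, and the dichotomy is proved.

\smallskip
If there are at most countably many profiles, alternative (ii) cannot occur. If $\Omega$ is star-shaped, there is no profile, and $J_\infty$ takes values in $\{E_*,2E_*,\dots\}$ by \eqref{Str}. The set where (i) holds is then $\{J_\infty<2E_*\}$, which is open by upper semicontinuity. \qed

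\end{document}
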